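\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{notat}{Notation}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\h}{\mathsf h}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}

\begin{document}

\title[Polynomial mixing of the BCZ map]{Polynomial mixing of the BCZ map and the index of Farey fractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the BCZ map, which generates the Farey fractions, with the first return maps of the horocycle flow to nearby cross-sections. We show that the delay between the two orbits oscillates with a power saving at all frequencies not too close to zero, and we deduce that the BCZ map is mixing of all orders at a polynomial rate. As an application, the autocorrelation $A(h)$ of the index of Farey fractions equals $9+O(h^{-\delta})$. This answers the question of Boca, Gologan and Zaharescu whether $A(h)$ is bounded.
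\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

{\em How much does a Farey fraction know about the one that comes $h$ places after it?} Let $q_1,q_2,\dots$ be the successive denominators in the Farey sequence of order $Q$. Hall and Shiu \cite{HS} call the integer $\nu_i=(q_{i-1}+q_{i+1})/q_i$ the {\em index} of the $i$th fraction. Its average tends to $3$ as $Q\to\infty$. Boca, Gologan and Zaharescu \cite{BGZ} proved that the average of $\nu_i\nu_{i+h}$ tends to a rational number $A(h)$. They showed that $A(h)\ll 1+\log h$, and asked whether $A(h)$ is bounded.

This is a question about the correlations of a single map. That map is a cross-section of the horocycle flow, but the known rates of mixing of the flow do not pass to a cross-section. We obtain a rate by comparing the cross-section with its neighbours. We begin with the definitions.

\begin{notat}
Let $\Omega=\{(a,b)\in(0,1]^2: a+b>1\}$, with the probability measure $dm=2\,da\,db$. For $f:\Omega\to\R$, let $\|f\|$ be the sum of the supremum of $|f|$ and the Lipschitz constant of $f$. The letter $c$ denotes a positive constant which may change from one occurrence to the next. Constants are absolute unless stated otherwise.
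\end{notat}

\begin{defin}[BCZ map]
Let $\nu(a,b)=\lfloor(1+a)/b\rfloor$. The map of Boca, Cobeli and Zaharescu \cite{BCZ} is
\[T:\Omega\to\Omega,\qquad T(a,b)=(b,\ \nu(a,b)\,b-a).\]
\end{defin}

The map $T$ is invertible and preserves $m$. It sends $(q_{i-1}/Q,q_i/Q)$ to $(q_i/Q,q_{i+1}/Q)$. By \cite{BGZ},
\[\int\nu\,dm=3,\qquad A(h)=\int\nu\cdot\nu\circ T^h\,dm.\]

\begin{rem}
Athreya and Cheung \cite{AC} proved that $T$ is ergodic and has zero entropy, and asked whether it is mixing. Cheung and Quas \cite{CQ} proved weak mixing, which Artiles \cite{Ar} extended to lattice surfaces. Artiles, Best and Bordignon \cite{ABB} recently proved that $T$ is mixing. We know of no published rate. Mixing alone does not bound $A(h)$, because $\nu\notin L^2(m)$.
\end{rem}

Our main results are the following.

\begin{thm}\label{t:mix}
For each $r\ge1$ there are $\delta_r,C_r>0$ with the following property. For all Lipschitz functions $f_0,\dots,f_r$ on $\Omega$ and all integers $n_0<\dots<n_r$,
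\[\Big|\int\prod_{i=0}^r f_i\circ T^{n_i}\,dm-\prod_{i=0}^r\int f_i\,dm\Big|\le C_r\,\Delta^{-\delta_r}\prod_{i=0}^r\|f_i\|,\]
where $\Delta=\min_i\,(n_i-n_{i-1})$.
\end{thm}

\begin{thm}\label{t:index}
There is $\delta>0$ such that $A(h)=9+O(h^{-\delta})$.
\end{thm}

Theorem~\ref{t:mix} also implies that some convolution power of the reduced maximal spectral type of $T$ is absolutely continuous; see Corollary~\ref{c:spec}. Our exponents are very small, and we do not decide whether $T$ has Lebesgue spectrum.

\subsection{Cross-sections and the horocycle flow}\label{ss:flow}
Let $\mathcal X$ be the space of unimodular lattices in $\R^2$. The horocycle flow on $\mathcal X$ is the action of $\h_t=\left(\begin{smallmatrix}1&0\\-t&1\end{smallmatrix}\right)$. We use two published results.

The first is due to Athreya and Cheung \cite{AC}. For $\omega=(a,b)$ put $\mathcal L_\omega=\Z(a,0)+\Z(b,1/a)$. This identifies $\Omega$ with the set of lattices having a nonzero horizontal vector of length at most $1$. The first return map of the flow to this set is $T$, and the return time is $1/(ab)\ge1$. In the resulting flow coordinates, the Haar probability measure is $3\pi^{-2}\,dm\,dt$. In particular the time $t_j(\omega)$ of the $j$th return satisfies
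\begin{equation}\label{e:kac}
\int t_j\,dm=\pi^2j/3 .
\end{equation}

The second is due to Ratner \cite{Ra}. Give $\mathcal X$ the metric induced by a right-invariant Riemannian metric on $\mathrm{SL}_2(\R)$. If $F$ is a bounded Lipschitz function on $\mathcal X$ of mean zero, then
\begin{equation}\label{e:ratner}
\Big|\int_{\mathcal X}F\cdot F\circ\h_t\Big|\ll\|F\|^2(1+|t|)^{-c}.
\end{equation}

\subsection{Comparing cross-sections}
Arnoux and Schmidt \cite{AS} compare two continued fraction algorithms by realizing both as first return maps of one flow. On the intersection of the two cross-sections the algorithms induce the same map, and an induction index records how many steps each of them takes. We apply this idea to $\Omega$ and the smaller cross-sections $\Omega_s=\{a\le1-s\}$. The $n$th return to $\Omega_s$ is the $(n+N)$th return to $\Omega$, for some {\em delay} $N$.

The map induced on $\Omega_s$ is conjugate to $T$. This was observed in \cite{AC}. It is also the basis of \cite{CQ}, where a delay equal to one is shown to have positive probability. The conjugacy lets us average over $s$. Its role is that of the shear in Marcus's proof that the horocycle flow is mixing of all orders \cite{Ma}, and Section~\ref{s:mix} follows the outline of that proof.

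\subsection{Cancellation at many scales}
The delay counts primitive lattice vectors in a thin rectangle. We treat $e^{i\theta N}$ as the kernel of an operator, whose variables are the width and the height of the rectangle. We gain a fixed factor at a positive proportion of scales. The model for this induction is Dolgopyat's method \cite{Do}, in the form used by Bourgain and Dyatlov \cite{BD} and by Dyatlov and Jin \cite{DJ}.

Here the phase is a step function, and the primitive vectors leave arbitrarily large holes. We therefore replace smoothness by an exact factorization on empty rectangles, and we control the holes by a large deviation estimate.

\subsection{Outline}
Section~\ref{s:map} describes the orbits of $T$ and of its induced maps. Section~\ref{s:prim} counts primitive vectors in thin rectangles, first at one scale and then at many. Section~\ref{s:osc} proves the oscillation estimate and bounds twisted ergodic sums. Theorem~\ref{t:mix} is proved in Section~\ref{s:mix}, and Theorem~\ref{t:index} in Section~\ref{s:index}.

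\section{The BCZ map and its induced maps}\label{s:map}

\subsection{Orbits as lists of vectors}
We use the coordinates $R=1/a\in[1,\infty)$ and $\beta=b/a\in\R/\Z$ on $\Omega$. In these, $dm=2R^{-3}\,dR\,d\beta$. Put
\[\Lambda_\beta=\{(q\beta-p,\ q):p,q\in\Z\},\]
so that $\mathcal L_\omega=\mathrm{diag}(1/R,R)\,\Lambda_\beta$. For an interval $I$ and an integer $q\ge1$,
\begin{equation}\label{e:mean}
\int_0^1\#\{p:q\beta-p\in I\}\,d\beta=|I| .
\end{equation}

The {\em list} of $\omega=(R,\beta)$ is the sequence $w_0=(1,0),w_1,w_2,\dots$ of primitive vectors $w_j=(\xi_j,q_j)$ of $\Lambda_\beta$ with $0<\xi_j\le R$ and $q_j\ge0$. It is ordered by increasing slope $\tau_j=q_j/\xi_j$. The flow preserves abscissae and lowers slopes at unit speed. Hence
\begin{equation}\label{e:list}
T^j\omega=(\xi_j/R,\ \xi_{j+1}/R),\qquad t_j=R^2\tau_j,\qquad\tau_{j+1}-\tau_j\ge R^{-2}.
\end{equation}
Increasing $R$ while keeping $\beta$ fixed inserts new vectors into the list.

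\subsection{The induced maps}
For $0\le s\le1/2$, let $T_s$ be the first return map of $T$ to $\Omega_s$. We have $m(\Omega_s)=(1-s)^2$.

\begin{lem}\label{l:conj}
The map $\phi_s(R,\beta)=(R/(1-s),\beta)$ is a bijection from $\Omega$ to $\Omega_s$. It carries $m$ to the normalized restriction of $m$, and $\phi_sT=T_s\phi_s$. Moreover $\int|f\circ\phi_s-f|\,dm\ll s\|f\|$.
\end{lem}

\begin{proof}
On lattices, $\phi_s$ is the action of $\mathrm{diag}(1-s,(1-s)^{-1})$. This matrix takes one cross-section to the other, and it takes orbits of the flow to orbits, preserving their orientation. This gives the conjugacy. The statement on measures follows from the formula for $dm$. Finally, $\phi_s(a,b)=(1-s)(a,b)$ whenever $(1-s)(a+b)>1$, which holds outside a set of measure $O(s)$.
\end{proof}

\subsection{Regularity of the iterates}
\begin{defin}
Let $d\ge1$. A {\em word of span $d$} is a product of at most four functions $f\circ T^j$, each with $\|f\|\le1$ and $0\le j\le d$.
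\end{defin}

\begin{lem}\label{l:word}
Let $g$ be a word of span $d$ and let $0<\epsilon<1$. There is a function $\tilde g$ with $|\tilde g|\le1$, $\|\tilde g\|\ll\epsilon^{-2}$ and $\int|g-\tilde g|\,dm\ll d\epsilon$.
\end{lem}

\begin{proof}
Let $\mathcal G$ be the set of $\omega$ such that $t_{d+1}(\omega)\le1/\epsilon$ and such that $T^j\omega$ is at distance more than $6\epsilon$ from $\partial\Omega$ for $0\le j\le d$. By \eqref{e:kac}, its complement has measure $O(d\epsilon)$.

Let $\omega=(a,b)\in\mathcal G$, and write $T^j\omega=(a_j,a_{j+1})$. Then $a_{j+1}=\nu_ja_j-a_{j-1}$ with integers $\nu_j$. The same recurrence holds for the $w_j$, since consecutive vectors of the list have determinant one. Write $w_j=q_j(b/a,1)-p_j(1,0)$, so that $a_j=q_jb-p_ja$. For $j\le d+1$ we have $q_j=aa_jt_j\le1/\epsilon$. Since $1/a\le t_1$, we also have $|p_j|=|a_jt_jb-a_j/a|\le1/\epsilon$.

If $\omega'=(a',b')$ is within $\epsilon^2$ of $\omega$, put $a_j'=q_jb'-p_ja'$. These numbers satisfy the same recurrence, and $|a_j'-a_j|\le2\epsilon$. So $(a_j',a_{j+1}')\in\Omega$ for $j\le d$. Now $T(a,b)$ is the only point $(b,x)\in\Omega$ with $x\equiv-a \pmod b$. Therefore $T^j\omega'=(a_j',a_{j+1}')$ for $j\le d$.

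It follows that $g|_{\mathcal G}$ has Lipschitz constant $O(\epsilon^{-2})$. Extend it to $\Omega$ with the same constant, and truncate at $\pm1$.
\end{proof}

\subsection{A rate in the ergodic theorem}
\begin{lem}\label{l:erg}
If $\|g\|\le1$ and $\int g\,dm=0$, then $\int\big|\sum_{j<K}g\circ T^j\big|\,dm\ll K^{1-c}$.
\end{lem}

\begin{proof}
Let $\epsilon$ be small. Cut $g$ off near $\partial\Omega$ and correct its mean by a multiple of a fixed bump function. This gives a function $g_\epsilon$ of mean zero, vanishing within $\epsilon$ of $\partial\Omega$, with $|g_\epsilon|\ll1$, $\|g_\epsilon\|\ll1/\epsilon$ and $\int|g-g_\epsilon|\,dm\ll\epsilon$.

Fix a smooth function $\vartheta$ of integral one supported in $(0,1)$. Put $F(\h_t\mathcal L_\omega)=g_\epsilon(\omega)\vartheta(t)$ for $0\le t<t_1(\omega)$, and $F=0$ elsewhere. For $0\le t\le1$ the inverse of the chart $(a,b,t)\mapsto\h_t\mathcal L_\omega$ has derivative $O(1/a)$, and $a\ge\epsilon$ on the support of $g_\epsilon$. Thus $\|F\|\ll\epsilon^{-2}$. By \eqref{e:ratner}, the function $\Phi=\int_0^{\sqrt K}F\circ\h_t\,dt$ has $L^2$ norm $O(\epsilon^{-2}K^{1/2-4\eta})$ for some absolute $\eta\in(0,1/2)$.

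By \eqref{e:kac}, $t_K\le K^{1+\eta}$ outside a set of measure $O(K^{-\eta})$. For such $\omega$ and every $t'\in[0,1)$,
\[\Big|\sum_{j<K}g_\epsilon(T^j\omega)\Big|=\Big|\int_0^{t_K}F(\h_t\mathcal L_\omega)\,dt\Big|\ll\sqrt K+\sum_{0\le i\le K^{1/2+\eta}}|\Phi(\h_{t'+i\sqrt K}\mathcal L_\omega)| .\]
Integrate over $(\omega,t')$. The integral in the statement is then $\ll K\epsilon+K^{1-\eta}+\epsilon^{-2}K^{1-3\eta}$. Take $\epsilon=K^{-\eta}$.
\end{proof}

\section{Primitive vectors in thin rectangles}\label{s:prim}

\subsection{One rectangle}
All rectangles are products of intervals of the form $(x,x']$, and lie in the upper half-plane. Let $N(P)$ be the number of primitive vectors of $\Lambda_\beta$ in the rectangle $P$, and put $\kappa=6/\pi^2$. For $z\ge1$ put
\[E_z(P)=\sum_{d>z}\#(d\Lambda_\beta\cap P).\]

\begin{defin}
A rectangle $P$ of width $u$ and height $v$ is {\em balanced} for $\beta$ if $\max(|\xi|/u,|q|/v)\ge|P|^{-3/5}$ for every nonzero $(\xi,q)\in\Lambda_\beta$.
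\end{defin}

This condition does not depend on the position of $P$.

\begin{lem}\label{l:count}
Let $P=I\times J$ have area $D\ge2$.
\begin{enumerate}
\item If $P$ is balanced and $1\le z\le D^{1/5}$, then
\[\sum_{z<d\le D^{1/5}}\#(d\Lambda_\beta\cap P)\ll D/z .\]
\item If $P$ is balanced, then every rectangle $P'\subset P$ satisfies
\[N(P')=\kappa|P'|+O\big(D^{4/5}+E_{D^{1/5}}(P)\big).\]
\item If $J\subset(0,Y]$ with $Y\ge1$, then $\int_0^1E_z(P)\,d\beta\ll D/z+|I|\log(eY)$. The second term can be omitted if $J=(0,Y]$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $P$ is balanced. We first show that
\begin{equation}\label{e:lattice}
\#(d\Lambda_\beta\cap P')=|P'|/d^2+O(1+D^{3/5}/d).
\end{equation}
Rescale the axes to make $P$ a unit square. A shortest nonzero vector of the image of $d\Lambda_\beta$ has length $\lambda_1\ge dD^{-3/5}$. The lattice lines parallel to it have spacing $\lambda_2\gg\lambda_1$, and $O(1+1/\lambda_2)$ of them meet $P'$. A slice of length $l$ contains $l/\lambda_1+O(1)$ lattice points. The lengths of the slices vary unimodally, so their sum is $1/\lambda_2$ times the rescaled area of $P'$, plus $O(1)$. This proves \eqref{e:lattice}.

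Summing \eqref{e:lattice} gives (1). Inserting it in $N(P')=\sum_d\mu(d)\#(d\Lambda_\beta\cap P')$ for $d\le D^{1/5}$, where $\mu$ is the M\"obius function, gives (2).

By \eqref{e:mean}, the mean of $\#(d\Lambda_\beta\cap P)$ is $|I|/d$ times the number of multiples of $d$ in $J$. That number is zero if $d>Y$, and it is always at most $|J|/d+1$. It is at most $|J|/d$ if $J=(0,Y]$. This gives (3).
\end{proof}

\begin{cor}\label{c:hole}
Let $P=I\times(0,Y]$ with $|I|\le1$. The set of $\beta$ for which $N(P)=0$ has measure $O(|P|^{-1/10})$.
\end{cor}

\begin{proof}
We may assume that $D=|P|$ is large. If $P$ is not balanced, then $\Lambda_\beta$ contains a vector with $|\xi|<|I|D^{-3/5}<1$ and $1\le q<YD^{-3/5}$. By \eqref{e:mean}, this has probability at most $2D^{-1/5}$. By Lemma~\ref{l:count}(3), $E_{D^{1/5}}(P)>D^{9/10}$ has probability $O(D^{-1/10})$. For all other $\beta$, Lemma~\ref{l:count}(2) gives $N(P)>0$.
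\end{proof}

\subsection{Blocks at many scales}\label{ss:blocks}
Let $D_0$ be a sufficiently large absolute constant, which we take to be an integer. Consider integers $D\ge D_0$ and $L\ge30$, and a real number $Y$ with $D^{2L}\le Y^{1/10}$. Put
\[B=D^2,\qquad M=DB^{L-1},\qquad s=M/Y,\qquad \mathcal Q=(R_0,R_0+s]\times(0,Y],\]
where $R_0$ is any real number. For $0\le k\le L$, let $\I_k$ be the partition of $(R_0,R_0+s]$ into $B^k$ equal intervals. Let $\J_k$ be the partition of $(0,Y]$ into $B^{L-k}$ equal intervals. As $k$ grows, $\I_k$ becomes finer and $\J_k$ becomes coarser.

\begin{defin}
For $1\le k\le L$, a {\em block of level $k$} is a rectangle $I\times J$ with $I\in\I_{k-1}$ and $J\in\J_k$. Its $B$ {\em rows} are the rectangles $I\times J'$ with $J'\in\J_{k-1}$ and $J'\subset J$. A block $P$ is {\em good} if it is balanced and $E_{D^{1/5}}(P)\le2D^{9/10}$.
\end{defin}

A block of level $k$ has width $u_k=sB^{1-k}$, height $v_k=YB^{k-L}$ and area $D$. We write $P_k(x,y)$ for the block of level $k$ containing $(x,y)$.

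\begin{prop}\label{p:good}
The set of $(\beta,x,y)\in[0,1]\times\mathcal Q$ such that $(x,y)$ lies in fewer than $L/4$ good blocks has normalized measure $O(D^{-L/100})$.
\end{prop}

\begin{proof}
Put $D_{(\ell)}=DB^\ell$, $z_\ell=D_{(\ell)}^{1/5}$ and $\ell_*=\lfloor L/4\rfloor$.

\medskip\noindent
{\bf Step 1: the shape of the lattice.} Call a level $k$ {\em tame} if, for every $0\le\ell<k$, the rectangles of width $u_{k-\ell}$ and height $v_k$ are balanced. Their area is $D_{(\ell)}$. In this step $\alpha_i$ and $q_i$ denote the partial quotients of $\beta$ and the denominators of its convergents.

Suppose that $k$ is not tame. Then for some $\ell$ there is a primitive vector $(\xi,q)$ with
\[|\xi|<u_{k-\ell}D_{(\ell)}^{-3/5},\qquad 1\le q<v_kD_{(\ell)}^{-3/5}.\]
Thus $q|\xi|<D_{(\ell)}^{-1/5}<1/2$. By Legendre's theorem the vector comes from a convergent, say $q=q_i$. Then $q|\xi|>1/\alpha$, where $\alpha=\alpha_{i+1}+2$. It follows that
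\[\alpha>D_{(\ell)}^{1/5}\ge D^{1/5},\qquad v_k>q_i>\frac1{\alpha u_{k-\ell}}=\frac{v_k}{\alpha D_{(\ell)}}>\frac{v_k}{\alpha^6}.\]
So a given index $i$ accounts for at most $1+6\log\alpha/\log B\le8\log\alpha/\log D$ levels that are not tame.

We also have $|\xi|<s$ and $q<Y$. By \eqref{e:mean}, after discarding a set of $\beta$ of measure $2/M$, we may assume that all such vectors have $q>Y/M^2$. Let $i_0$ be the first index with $q_{i_0}>Y/M^2$. Since $q_{i+2}\ge2q_i$, only the first $O(L\log D)$ indices $i\ge i_0$ can occur.

Put $\zeta_i=(\alpha_{i+1}+2)^{1/2}$ if $\alpha_{i+1}+2>D^{1/5}$, and $\zeta_i=1$ otherwise. Given $\alpha_1,\dots,\alpha_i$, the probability that $\alpha_{i+1}=j$ is at most $2/j^2$ \cite{Kh}. So the conditional mean of $\zeta_i$ is $1+O(D^{-1/10})$. Since $i_0$ is a stopping time, the product of the $\zeta_i$ over the above indices has mean at most
\[\exp\big(O(LD^{-1/10}\log D)\big)\le2^L .\]
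If more than $L/4$ levels are not tame, this product exceeds $D^{L/64}$. Hence this happens with probability at most $2/M+2^LD^{-L/64}$.

\medskip\noindent
{\bf Step 2: large divisors.} Fix $(x,y)$. We have $D/z_{\ell_*}\le D^{-L/20}$ and $s\log(eY)\ll D^{-L}$. By Lemma~\ref{l:count}(3), outside a set of $\beta$ of measure $O(LD^{-L/20})$, we have $E_{z_{\ell_*}}(P_k(x,y))=0$ for every $k$.

\medskip\noindent
{\bf Step 3: the remaining divisors.} Fix $\beta$ and $y$. For a tame level $k>\ell_*$ and $1\le\ell\le\ell_*$, let $\mathcal E_{k,\ell}$ be the set of $x$ such that
\[\sum_{z_{\ell-1}<d\le z_\ell}\#\big(d\Lambda_\beta\cap P_k(x,y)\big)>D^{1-\ell/10}.\]
It is a union of intervals of $\I_{k-1}$. As $x$ ranges over an interval of $\I_{k-1-\ell}$, the blocks $P_k(x,y)$ fill a balanced rectangle of area $D_{(\ell)}$. By Lemma~\ref{l:count}(1), the mean of the displayed sum over that interval is $\ll D/z_{\ell-1}\le D^{1-\ell/5}$. Therefore $\mathcal E_{k,\ell}$ occupies a proportion at most $D^{-\ell/20}$ of each interval of $\I_{k-1-\ell}$.

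Attach to $\mathcal E_{k,\ell}$ the window of levels $(k-\ell,k]$. Consider a family of these sets with disjoint windows of total length $\ell'$. Conditioning successively, from the highest window down, shows that their intersection has normalized measure at most $D^{-\ell'/20}$.

Call $k$ {\em spoiled} at $x$ if $x\in\mathcal E_{k,\ell}$ for some $\ell$. Choose the highest spoiled level and one of its windows. Then choose the highest spoiled level below that window, and continue. The chosen windows are disjoint and cover all spoiled levels. There are at most $3^L$ families of disjoint windows. So more than $L/4$ levels are spoiled with probability at most $3^LD^{-L/80}$.

\medskip
Outside the exceptional sets of the three steps, at least $L/4$ levels $k>\ell_*$ are tame and not spoiled. For these, $P_k(x,y)$ is balanced and
\[E_{z_0}(P_k(x,y))\le\sum_{\ell\ge1}D^{1-\ell/10}\le2D^{9/10}.\]
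Since $D_0$ is large, the exceptional sets have total measure $O(D^{-L/100})$.
\end{proof}

\section{Oscillation of the delay}\label{s:osc}

We keep the notation of Section~\ref{ss:blocks}, and put
\[N(x,y)=N\big((R_0,x]\times(0,y]\big).\]
Let $0<|\theta|\le\pi$. The quantity to be estimated is
\[\mathcal M(\beta)=\sup_{|f|\le1}\frac1{sY}\int_{R_0}^{R_0+s}\Big|\int_0^Ye^{i\theta N(x,y)}f(y)\,dy\Big|\,dx ,\]
where $f$ runs over measurable complex functions.

\subsection{Contracting blocks}
Call a row $I\times J'$ {\em empty} if it contains no primitive vector. On an empty row, $N(x,y)$ is the sum of a function of $x$ and a function of $y$. So the functions $x\mapsto e^{i\theta N(x,y)}$, for $y\in J'$, span a single line $V_{J'}\subset L^2(I)$. If the row is not empty, put $V_{J'}=L^2(I)$.

\begin{defin}
Let $0<\rho<1$. A block is {\em $\rho$-contracting} if
\[\Big\|\sum_{J'}F_{J'}\Big\|_2^2\le\rho^2B\sum_{J'}\|F_{J'}\|_2^2\qquad\text{whenever }F_{J'}\in V_{J'},\]
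the sums being over its rows.
\end{defin}

By the Cauchy--Schwarz inequality, every block satisfies this inequality with $\rho$ replaced by $1$.

\begin{lem}\label{l:scales}
Fix $\beta$, and suppose that every good block is $\rho$-contracting. Let $G(x,y)$ be the number of good blocks containing $(x,y)$. Then
\[\mathcal M(\beta)\le\frac{\rho^{L/4}}{1-\rho}+\frac{|\{G<L/4\}|}{|\mathcal Q|}.\]
\end{lem}

\begin{proof}
Normalize both sides of $\mathcal Q$ to have measure one. Let $G_k(x,y)$ count the good blocks of level at most $k$ containing $(x,y)$. Fix $f$ with $|f|\le1$, and a complex number $z$ with $|z|=1/\rho$. For $J\in\J_k$ put
\[F_J(x)=\int_Jz^{G_k(x,y)}e^{i\theta N(x,y)}f(y)\,dy .\]

Let $I\times J$ be a block of level $k$. For fixed $y$, the function $G_{k-1}(\cdot,y)$ is constant on $I$. Hence $F_{J'}|_I\in V_{J'}$ for each row. On $I$ we have $F_J=z\sum F_{J'}$ if the block is good, and $F_J=\sum F_{J'}$ otherwise. In both cases
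\[\int_I|F_J|^2\le B\sum_{J'}\int_I|F_{J'}|^2 .\]
Thus $\sum_{J\in\J_k}|J|^{-1}\|F_J\|_2^2$ does not increase with $k$. It is at most $1$ for $k=0$. For $k=L$ we conclude that
\[\Big\|\sum_jz^j\int\mathbf 1_{\{G=j\}}\,e^{i\theta N}f\,dy\Big\|_2\le1\qquad\text{whenever }|z|=1/\rho .\]
By Cauchy's formula, the coefficient of $z^j$ has norm at most $\rho^j$. Use this bound for $j\ge L/4$, and the trivial bound on the set $\{G<L/4\}$.
\end{proof}

\subsection{Good blocks are contracting}
To obtain an exponent independent of $\theta$, we let the area of the blocks grow as $\theta$ tends to zero.

\begin{lem}\label{l:contract}
Let $D=\max(D_0,\lceil|\theta|^{-20/19}\rceil)$. Then every good block is $D^{-c}$-contracting, for an absolute $c>0$.
\end{lem}

\begin{proof}
Let $\Pi_{J'}$ be the orthogonal projection onto $V_{J'}$. The squared norm of the summation map $\bigoplus V_{J'}\to L^2(I)$ is $\|\sum\Pi_{J'}\|$. We must therefore show that $\|\sum\Pi_{J'}\|\le D^{-2c}B$.

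Rescale the block to the unit square. By Lemma~\ref{l:count}(2), a subrectangle with sides $u$ and $v$ contains $\kappa Duv+O(D^{9/10})$ primitive vectors. In particular, at most $D$ rows are not empty. For an empty row, let $e_{J'}=e^{i\theta N(\cdot,y')}$, where $y'$ is its upper end. This is a unit vector. For two empty rows with $y'<y''$,
\begin{equation}\label{e:gram}
|\langle e_{J'},e_{J''}\rangle|=\Big|\int_0^1e^{i\theta N((0,u]\times(y',y''])}\,du\Big| .
\end{equation}

\medskip\noindent
{\bf Case: $D>D_0$.} Here $|\theta|\asymp D^{-19/20}$. With $v=y''-y'$, the right side of \eqref{e:gram} is at most
\[\Big|\int_0^1e^{i\theta\kappa Duv}\,du\Big|+O(|\theta|D^{9/10})\ll\frac{D^{-1/20}}v .\]
The values of $v$ are multiples of $1/B$. So each row of the Gram matrix of the $e_{J'}$ has absolute sum $O(BD^{-1/20}\log D)$. This bounds the norm of the sum of the projections for the empty rows. The other rows add at most $D=B/D$. The total is at most $BD^{-1/25}$.

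\medskip\noindent
{\bf Case: $D=D_0$.} Here $|\theta|\ge D_0^{-19/20}$. The central square of side $1/2$ contains a primitive vector $w$. Since the block is balanced, any other lattice vector is at distance at least $\lambda=D^{-3/5}$ from $w$ in the maximum norm.

Each of the two open horizontal strips of height $\lambda/2$ just below and just above $w$ contains more than $D$ complete rows, since $B\lambda=D^{7/5}$. Choose an empty row in each strip. Within distance $\lambda/2$ of the abscissa of $w$, the count in \eqref{e:gram} has a single jump. It has size one and is located at that abscissa. Hence
\[|\langle e_{J'},e_{J''}\rangle|\le1-\lambda+\lambda\cos(\theta/2).\]
Since $\|\Pi_{J'}+\Pi_{J''}\|=1+|\langle e_{J'},e_{J''}\rangle|$, we get
\[\Big\|\sum\Pi_{J'}\Big\|\le B-\lambda\big(1-\cos(\theta/2)\big).\]
This is at most $D_0^{-2c}B$ for some $c>0$ depending only on $D_0$.
\end{proof}

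\begin{prop}\label{p:osc}
There is $c_0\in(0,1)$ with the following property. Let $Y$ be large and $Y^{-c_0}\le|\theta|\le\pi$. Then there is $s\in[Y^{-1},Y^{-9/10}]$ such that, for every $R_0$,
\[\int_0^1\mathcal M(\beta)\,d\beta\ll Y^{-c_0}.\]
\end{prop}

\begin{proof}
Take $D$ as in Lemma~\ref{l:contract}. If $c_0\le1/1000$, then $D\le Y^{1/600}$. Let $L$ be the largest integer with $D^{2L}\le Y^{1/10}$. Then $L\ge30$ and $D^L\ge Y^{1/40}$. Define $s$ as in Section~\ref{ss:blocks}. Lemmas~\ref{l:scales} and~\ref{l:contract} and Proposition~\ref{p:good} bound the integral by $O(D^{-cL})=O(Y^{-c/40})$, with $c$ independent of $c_0$.
\end{proof}

\subsection{Twisted ergodic sums}
\begin{prop}\label{p:twist}
Suppose that $\|g\|\le1$ and $\int g\,dm=0$. Then, uniformly in $\theta\in[-\pi,\pi]$, the sum $S_K=\sum_{j<K}e^{ij\theta}g\circ T^j$ satisfies $\|S_K\|_2\ll K^{1-c}$.
\end{prop}

\begin{proof}
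Since $|S_K|\le K$, it suffices to bound the $L^1$ norm. We may assume that $K$ is large. Put $\eta=c_0/2$ and $Y=2K^{1+\eta}$.

If $|\theta|<Y^{-c_0}$, cut the sum into pieces of length $\lfloor K^{\eta}\rfloor$. On each piece the factor $e^{ij\theta}$ is constant up to $O(K^{-\eta})$, so Lemma~\ref{l:erg} gives the result.

Otherwise take $s$ from Proposition~\ref{p:osc}, and put
\[\Theta(R_0,\beta)=\frac1s\int_{R_0}^{R_0+s}|S_K(R,\beta)|\,dR .\]
The density $2R^{-3}$ is decreasing, so $\int|S_K|\,dm\le\int\Theta\,dm+2sK$. By \eqref{e:kac}, the points $\omega=(R_0,\beta)$ with $t_K(\omega)>K^{1+\eta}$ contribute $O(K^{1-\eta})$ to $\int\Theta\,dm$.

Fix any other point $\omega$. Let $(w_j)$ be its list, and put $y_j=R_0\tau_j$. By \eqref{e:list}, the $y_j$ are $1/R_0$-separated and $y_K\le Y/2$. For $R\in(R_0,R_0+s]$, the list of $(R,\beta)$ is obtained by inserting the primitive vectors $(\xi,q)$ with $R_0<\xi\le R$ and $q\ge1$. For $j\le K$, such a vector precedes $w_j$ exactly when $q<\xi\tau_j$, and
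\[y_j\le\xi\tau_j\le\min(y_j+sY,\ Y).\]
In particular, the inserted vectors that precede $w_K$ lie in $\mathcal Q$.

Call $j<K$ {\em regular} if no primitive vector of $\mathcal Q$ has its ordinate in $[y_j,y_j+sY+1]$ or its slope in $(\tau_j,\tau_{j+1})$. All but $O(N(\mathcal Q)R_0sY)$ of the indices are regular. Let $j$ be regular. Then the position of $w_j$ in the list of $(R,\beta)$ is $j+N(R,y)$, for every $y\in[y_j,y_j+1/R_0)$. Moreover $w_j$ is still followed by $w_{j+1}$. So the corresponding point of the orbit of $(R,\beta)$ is $(\xi_j/R,\xi_{j+1}/R)$, which is within $O(s)$ of $T^j\omega$.

The first $K$ vectors of the two lists differ by at most $N(\mathcal Q)$ insertions and as many omissions. It follows that
\[S_K(R,\beta)=R_0\int_0^Ye^{i\theta N(R,y)}f(y)\,dy+O\big(sK+N(\mathcal Q)R_0sY\big),\]
where
\[f=\sum_{j<K}e^{ij\theta}g(T^j\omega)\,\mathbf 1_{[y_j,\,y_j+1/R_0)} .\]
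The function $f$ does not depend on $R$, and $|f|\le1$. Hence
\[\Theta(\omega)\ll R_0Y\mathcal M(\beta)+sK+N(\mathcal Q)R_0sY .\]
By \eqref{e:mean}, the mean of $N(\mathcal Q)$ over $\beta$ is at most $sY\le Y^{1/10}$. Also $\int R_0\,dm=2$. Proposition~\ref{p:osc} now gives
\[\int|S_K|\,dm\ll K^{1-\eta}+Y^{1-c_0}+sK+Y^{1/5}\ll K^{1-c}.\qedhere\]
\end{proof}

For a bounded real function $g$, put $\gamma_g(l)=\int g\cdot g\circ T^l\,dm-(\int g\,dm)^2$.

\begin{cor}\label{c:wiener}
There is $c_1\in(0,1)$ such that every word $g$ of span $d$ satisfies
\[\frac1K\sum_{|l|\le K}|\gamma_g(l)|\ll dK^{-c_1}.\]
\end{cor}

\begin{proof}
Suppose first that $\|g\|\le1$ and $\int g\,dm=0$. Integrate the identity
\[\sum_{|l|<K}(1-|l|/K)\,\gamma_g(l)e^{il\theta}=\|S_K\|_2^2/K\]
against the spectral measure of $g$. This gives $\sum_{|l|<K}(1-|l|/K)\gamma_g(l)^2\ll K^{1-c}$. Replace $K$ by $2K$ and apply the Cauchy--Schwarz inequality. The average in the statement is thus $O(\|g\|^2K^{-c})$ for every Lipschitz $g$. For a word, Lemma~\ref{l:word} gives the bound $O(d\epsilon+\epsilon^{-4}K^{-c})$. Take $\epsilon=K^{-c/5}$.
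\end{proof}

\section{Mixing of all orders}\label{s:mix}

In this section constants may depend on $r$.

\begin{proof}[Proof of Theorem~\ref{t:mix}]
We argue by induction on $r$. The statement for a single function, which is the case $r=0$, is trivial. Assume the statement for $r$ functions. By Lemma~\ref{l:word}, with $\epsilon$ a small negative power of $\Delta$, there is $\delta\in(0,1)$ such that all words $g_1,\dots,g_r$ of span $d$ satisfy
\begin{equation}\label{e:ind}
\int\prod_{i=1}^rg_i\circ T^{n_i}\,dm=\prod_{i=1}^r\int g_i\,dm+O(d\Delta^{-\delta}).
\end{equation}

The induction hypothesis also covers the case where $f_r$ is constant. So we may assume that $\int f_r\,dm=0$, that $\|f_i\|\le1$, that $n_0=0$, and that $\Delta$ is large. Put $n=n_r$ and $\gamma=\gamma_{f_r}$. We must bound $\mathcal C=\int\prod_{i=0}^rf_i\circ T^{n_i}\,dm$. Set
\[K=\lfloor\Delta^{\delta/2}\rfloor,\qquad M=\lfloor\Delta^\eta\rfloor,\]
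where $0<\eta\le\delta/4$ will be chosen small. Thus $M^2\le K$ and $M^4\le n$.

\medskip\noindent
{\bf Step 1: passing to a smaller cross-section.} For $0\le s\le1/2$ put
\[N_i(s,\omega)=\#\{1\le j\le n_i:T^j\omega\notin\Omega_s\}.\]
Let $s\le M/n$. Then $\int N_i(s,\cdot)\,dm\le2M$. By Lemma~\ref{l:conj} and the invariance of $m$,
\[\mathcal C=\int\prod_{i=0}^rf_i\circ\phi_s\circ T^{n_i}\,dm+O(s)=\int_{\Omega_s}\prod_{i=0}^rf_i\circ T_s^{n_i}\,dm+O(s).\]
Suppose that $\omega\in\Omega_s$, that $N_i(s,\omega)\le M^2$, and that $T^j\omega\in\Omega_s$ for $n_i\le j\le n_i+M^2$. Then $T_s^{n_i}\omega=T^{n_i+N_i(s,\omega)}\omega$. These conditions fail on a set of measure $O(1/M+M^3/n)=O(1/M)$. Hence
\[\mathcal C=\int f_0W_s\,dm+O(1/M),\qquad W_s(\omega)=\prod_{i=1}^rf_i\big(T^{n_i+N_i(s,\omega)}\omega\big).\]
Write $\mathbb E$ for the average over $s,s'\in[0,M/n]$. Averaging over $s$ and applying the Cauchy--Schwarz inequality gives
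\begin{equation}\label{e:cs}
\mathcal C^2\ll\mathbb E\int W_sW_{s'}\,dm+M^{-2}.
\end{equation}

\medskip\noindent
{\bf Step 2: separating the delays from the observables.} Fix $s$, $s'$ and integers $j_i,j_i'\in[0,M^2]$. Let $\chi$ be the indicator of the set where $N_i(s,\cdot)=j_i$ and $N_i(s',\cdot)=j_i'$ for $1\le i\le r$. On this set $W_sW_{s'}=U$, where
\[U=\prod_{i=1}^rg_i\circ T^{n_i},\qquad g_i=f_i\circ T^{j_i}\cdot f_i\circ T^{j_i'}.\]
We have $\chi(T\omega)=\chi(\omega)$ unless $T\omega$ or one of the points $T^{n_i+1}\omega$ lies outside $\Omega_{M/n}$. So $\int|\chi\circ T-\chi|\,dm\ll M/n$. With $\bar U=K^{-1}\sum_{l<K}U\circ T^l$, it follows that
\[\int\chi U\,dm=\int\chi\bar U\,dm+O(KM/n).\]

Put $u=\prod_i\int g_i\,dm$. By \eqref{e:ind}, $\int\bar U\,dm=u+O(K\Delta^{-\delta})$. For $0\le l,l'<K$, the functions $g_i\circ T^l\cdot g_i\circ T^{l'}$ are words of span $2K$. So \eqref{e:ind} also gives
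\[\int U\circ T^l\cdot U\circ T^{l'}\,dm=u^2+O\Big(\sum_i|\gamma_{g_i}(l-l')|+K\Delta^{-\delta}\Big).\]
Average over $l$ and $l'$, and use Corollary~\ref{c:wiener}. We obtain
\[\|\bar U-u\|_2^2\ll M^2K^{-c_1}+K\Delta^{-\delta}.\]
Therefore $\int\chi U\,dm=u\int\chi\,dm+O(M\Delta^{-c_2})$, where $c_2>0$ does not depend on $\eta$.

Since $f_r$ has mean zero, $|u|\le|\gamma(j_r-j_r')|$. We sum over the $O(M^{4r})$ choices of the $j_i$ and $j_i'$. Larger values of the delays occur on a set of measure $O(1/M)$. If $\eta\le c_2/(4r+2)$, we conclude that
\begin{equation}\label{e:sep}
\Big|\int W_sW_{s'}\,dm\Big|\le\int\big|\gamma\big(N_r(s,\omega)-N_r(s',\omega)\big)\big|\,dm+O(1/M).
\end{equation}

\medskip\noindent
{\bf Step 3: the delay is spread out.} Put $G=M^{c_1/3}$. Call $s\in[0,M/n]$ {\em active} for $\omega$ if $N_r(s+G/n,\omega)>N_r(s,\omega)$. For $\omega=(R,\beta)$ with $R\le n/G$, consider the rectangle
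\[\big(R(1-s-G/n),\ R(1-s)\big]\times\big(0,\ n/(2R)\big].\]
It has width at most $1$ and area $G/2$. A primitive vector in it has slope at most $n/R^2\le\tau_n$. Such a vector is therefore one of $w_1,\dots,w_n$, and it makes $s$ active. The set $\{R>n/G\}$ has measure at most $1/G$. By Corollary~\ref{c:hole}, each $s$ is thus active outside a set of $\omega$ of measure $O(G^{-1/10})$.

Outside a set of measure $2/G$, we have $N_r(M/n,\omega)\le MG$. Fix such an $\omega$, and fix $s'$. The function $N_r(\cdot,\omega)$ is nondecreasing. So the active values of $s$ at which it takes a given value lie in an interval of length $G/n$. The active values therefore contribute at most
\[\frac GM\sum_{|l|\le MG}|\gamma(l)|\ll G^2M^{-c_1}=G^{-1}\]
to the average over $s$ of the integrand in \eqref{e:sep}. Together with \eqref{e:cs}, this gives $\mathcal C^2\ll G^{-1/10}$. Since $G$ is comparable to a fixed positive power of $\Delta$, the induction is complete.
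\end{proof}

\begin{cor}\label{c:spec}
Let $\sigma$ represent the maximal spectral type of $T$ on the functions of mean zero. For every integer $k>1/(2\delta_1)$, the $k$th convolution power of $\sigma$ is absolutely continuous.
\end{cor}

\begin{proof}
Choose real functions $f_i$ of mean zero, with $\|f_i\|\le1$, that span a dense subspace of the mean-zero functions in $L^2(m)$. Let $\sigma_i$ be their spectral measures. We may take $\sigma=\sum2^{-i}\sigma_i$. Its Fourier coefficients are $O(|l|^{-\delta_1})$, so those of its $k$th convolution power are square summable.
\end{proof}

\section{The index of Farey fractions}\label{s:index}

\subsection{Pairs of short vectors}
We view $R=1/a$ as a function on $\Omega$. Since $\nu\le2/b=2R\circ T$, a large index comes from a short vector. For $X\ge Z\ge1$ put
\[p_h(X,Z)=m\{X\le R<2X,\ R\circ T^h\ge Z\}.\]
The trivial bound $p_h(X,Z)\le X^{-2}$ loses a logarithm in the estimate for $A(h)$. To improve it, we again vary the width of the cross-section.

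\begin{lem}\label{l:tail}
If $X^{1/2}<Z\le X$ and $h\ge2$, then $p_h(X,Z)\ll X^{-2}Z^{-1/20}\log h$.
\end{lem}

\begin{proof}
We may assume that $Z$ is large and that the set is not empty. For a point of the set, $\xi_0=1\le R/X$ and $\xi_h\le R/Z$. Consider the vectors $iw_0+jw_h$ with $1\le i\le X/2$, $1\le j\le Z/2$ and $\gcd(i,j)=1$. They have abscissa at most $R$, and their slopes are distinct and lie in $(0,\tau_h)$. Each has a positive multiple in the list. Hence $XZ\ll h$.

In particular $X^{3/2}\ll h$. By \eqref{e:kac}, the set where $t_h>h^3$ has measure $O(h^{-2})=O(X^{-2}Z^{-1})$. For the remaining points, $h/(4X^2)<\tau_h\le h^3$. This range is covered by $O(\log h)$ intervals $(H,2H]$ with $H\ge h/(4X^2)$.

Fix such an interval, and put $s=Z^{1/2}/(XH)$. Then $s\ll Z^{-1/2}$, so $s\le1$. Call $(R,\beta)$ {\em covered} if the rectangle $(R,R+s]\times(0,XH]$ contains a primitive vector. Its area is $Z^{1/2}$. By Corollary~\ref{c:hole}, the points with $X\le R<2X$ that are not covered have measure $O(X^{-2}Z^{-1/20})$.

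Fix $\beta$ and a vector $w$ with slope in $(H,2H]$. Suppose that $R\ge X$, that $(R,\beta)$ is covered, and that $w$ has position $h$ in its list. A vector in the above rectangle has slope less than $H$. So for $R'\ge R+s$, the position of $w$ in the list of $(R',\beta)$ exceeds $h$. Thus each $w$ is the $h$th vector for a set of covered values of $R$ of length at most $s$.

The vectors $w=(\xi,q)$ that concern us have $0<\xi\le2X/Z$ and $1\le q\le4XH/Z$. By \eqref{e:mean}, their mean number is at most $8X^2H/Z^2$. The density of $m$ is at most $2X^{-3}$. So the covered points contribute
\[\ll X^{-3}\cdot s\cdot X^2HZ^{-2}=X^{-2}Z^{-3/2}.\]
Summing over the values of $H$ completes the proof.
\end{proof}

\subsection{The limit of $A(h)$}
\begin{proof}[Proof of Theorem~\ref{t:index}]
Let $V$ be a large integer, and put
\[\nu_V=\min(\nu,V)=\sum_{j=1}^V\mathbf 1_{\{\nu\ge j\}}.\]
Since $m\{\nu\ge j\}\le4/j^2$, we have $\int\nu_V\,dm=3+O(1/V)$. Each set $\{\nu\ge j\}$ is the intersection of $\Omega$ with a half-plane. Its indicator is therefore within $O(\epsilon)$ in $L^1$ of a function with values in $[0,1]$ and norm $O(1/\epsilon)$. Theorem~\ref{t:mix}, with $\epsilon=h^{-\delta_1/3}$, gives
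\begin{equation}\label{e:trunc}
\int\nu_V\cdot\nu_V\circ T^h\,dm=9+O\big(V^{-1}+V^2h^{-\delta_1/3}\big).
\end{equation}

Since $\nu\le2R\circ T$, the difference between $A(h)$ and this integral lies between $0$ and
\[4\int R\cdot R\circ T^h\ \mathbf 1_{\{\max(R,\,R\circ T^h)>V/2\}}\,dm .\]
The involution $\iota(a,b)=(b,a)$ preserves $m$ and satisfies $\iota T\iota=T^{-1}$. So $\iota T^{-1}$ preserves $m$ and $R$, and conjugates $T$ to $T^{-1}$. It follows that the law of the pair $(R,R\circ T^h)$ is symmetric. The last integral is therefore
\[\ll\sum_{X\ge V/4}\ \sum_{1\le Z\le X}XZ\,p_h(X,Z),\]
where $X$ and $Z$ run over powers of two. Use the trivial bound when $Z\le X^{1/2}$, and Lemma~\ref{l:tail} otherwise. The sum is
\[\ll\sum_{X\ge V/4}\big(X^{-1/2}+X^{-1/20}\log h\big)\ll V^{-1/20}\log h .\]
Taking $V=\lceil h^{\delta_1/9}\rceil$ here and in \eqref{e:trunc} proves the theorem.
\end{proof}

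\end{document}
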